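# A zero-free half-plane for all Hecke L-functions and for elliptic curves with complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the L-function of every unitary Hecke character, of finite or infinite order and over any number field, has no zeros in $\Re s>35/36$. This gives the quasi-Riemann hypothesis for CM elliptic curves and a power saving in Hecke's equidistribution theorem. The proof rests on a functional equation that takes a sum of reciprocals of quartic twists of L-functions to sums of the same kind.

## 1. Introduction

### Previous results

OpenAI [O] proved that finite-order Hecke L-functions over $\mathbb Q(\sqrt{-3})$ have no zeros in $\Re s>7/8$. Liu [L1] and Xu–Sang [XS] lowered the constant slightly. For finite-order characters over arbitrary number fields, Cureton–Thorner [CT] obtained $31/32$, and Liu obtained $0.87488\ldots$ [L2] and then $0.87446\ldots$ [L3].

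Alpöge and Claude [AC] have since given a formally verified proof of the Riemann hypothesis for Dirichlet L-functions. Liu [L4] has announced it for the Dedekind zeta functions of totally real and CM fields. The preprint [P], which I have not been able to examine, concerns the Riemann hypothesis for all number fields.

The results just described concern characters of finite order and their norm twists, as does the Riemann hypothesis for Dedekind zeta functions. They do not cover Hecke's Grössencharaktere, such as $(a)\mapsto (a/|a|)^4$ on $\mathbb Z[i]$. They therefore do not cover the L-function of any elliptic curve. For these characters, the best zero-free region I know of is Coleman's [C]. It is of Vinogradov–Korobov type and narrows towards $\Re s=1$.

### Results

**Theorem 1.** Let $K$ be a number field and $\eta$ a continuous unitary character of $\mathbb A_K^\times/K^\times$. Then $L(s,\eta)$ has no zeros in $\Re s>35/36$.

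**Corollary 2.**

1. If $E$ is an elliptic curve over a number field $K$, with complex multiplication over $\overline K$, then $L(E/K,s)\neq0$ for $\Re s>\frac32-\frac1{36}$. The same holds for abelian varieties with complex multiplication defined over $K$.
2. The L-function of any finite-dimensional unitary representation of the Weil group of $K$ has neither zeros nor poles in $35/36<\Re s<1$.
3. Let $E/\mathbb Q$ have complex multiplication, and write $a_p=2\sqrt p\cos\theta_p$. Uniformly for intervals $I\subset[0,\pi]$,
$$\#\{p\le x \text{ split in the CM field}:\theta_p\in I\}=\frac{|I|}{2\pi}\operatorname{Li}(x)+O_{E,\varepsilon}(x^{35/36+\varepsilon}).$$
Gaussian primes of norm at most $x$ are equidistributed in sectors with the same error term.

The theorem is new for the characters that are not norm twists of finite-order ones. For finite-order characters its constant is weaker than those above. It does not treat modular forms without complex multiplication. The proof uses none of the recent zero-free results.

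### The method

Three ideas come from [O]:

- a Gauss sum can absorb the Möbius function;
- in a family of power residue twists, the perfect powers give many copies of one L-function;
- an auxiliary L-function in the numerator singles out those copies.

Ji [J] used quartic Gauss sums and Kubota's series to obtain $599/600$ for $\zeta_{\mathbb Q(i)}$. The passage to a cyclotomic extension follows [CT].

The new ingredient is a symmetry. We average Kubota's quartic series over cubes $h^3$. Poisson summation in $h$ turns this average into, essentially,
$$\sum_u |u|^{-z}\,\frac{L(r,\chi_u)}{L(t,\eta\bar\chi_u)},$$
where $\chi_u$ is a quartic character. If we apply Kubota's functional equation before Poisson summation, we get series of the same shape, with $3t+z$ and $r+z$ unchanged.

A zero $\rho$ of $L(t,\eta)$ gives the first expansion a triple residue at $(t,r,z)=(\rho,1,\frac14)$. The second expansion has no matching term, and one zero-density estimate bounds everything else on both sides. We work at bounded height throughout, so the archimedean component of $\eta$ never has to be made explicit.

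## 2. Notation and standard facts

Put $F=K(\mu_8)$. Then $L(s,\eta\circ N_{F/K})=\prod_\chi L(s,\eta\chi)$, where $\chi$ runs over the characters of $\mathrm{Gal}(F/K)$. No factor has a pole in $0<\Re s<1$, and by Hecke's theorem none vanishes in $\Re s\ge1$. So it suffices to prove Theorem 1 over a field $F\supset\mu_8$.

Let $S$ be a finite set of places containing:

- the archimedean places and those above 2;
- the places ramified in $F/\mathbb Q$ or for the character under study;
- all primes of norm below a large absolute constant.

Enlarge $S$ so that the ring $R$ of $S$-integers is principal. Put $F_S=\prod_{v\in S}F_v$ and $|x|=\prod_{v\in S}|x|_v$, so that $|c|=\#R/cR$. Let $e$ be the standard additive character of $F_S$. The lattice $R$ is self-dual for $e$. The letter $p$ denotes a prime of $R$, and $q=|p|$. Set
$$\mathcal M=(R\smallsetminus0)/R^{\times4},\qquad G=F_S^\times/F_S^{\times4},\qquad n_0=[R^\times:R^{\times4}].$$
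The group $G$ is finite. Each $u\in\mathcal M$ factors as $u=u_0k^4$, where $u_0\in\mathcal M$ is fourth-power-free, and both $u_0$ and the ideal $(k)$ are unique.

Let $\Omega$ be the group of continuous unitary characters of $F_S^\times$ that are trivial on $R^{\times4}$. It contains the characters of $G$. The members of $\Omega$ trivial on $R^\times$, viewed as functions of ideals, are exactly the unitary Hecke characters unramified outside $S$. We call these simply *Hecke characters*.

Let $\left(\frac ac\right)$ be the quartic residue symbol, extended by zero, and put $\chi_u(c)=\left(\frac uc\right)$. This is a ray class character of modulus $\ll|\operatorname{rad}u|$. It is principal exactly when $u$ is a fourth power. From now on L-functions omit the Euler factors in $S$, and $L(s,\eta\chi_u)$ also omits those dividing $u$. This does not affect zeros in $\Re s>0$.

The Gauss sums $g(m,c)=\sum_{a\bmod c}\left(\frac ac\right)e(am/c)$ depend only on the classes of $m$ and $c$ modulo $R^{\times4}$. For $(a,c)=1$ and $(c_1,c_2)=1$ they satisfy
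$$g(am,c)=\overline{\left(\tfrac ac\right)}g(m,c),\qquad g(m,c_1c_2)=\left(\tfrac{c_1}{c_2}\right)\left(\tfrac{c_2}{c_1}\right)g(m,c_1)g(m,c_2).\tag{1}$$

We use the following known results.

**(F1) Reciprocity.** There is a bicharacter $\langle\,,\rangle$ on $G$ with $\left(\frac bc\right)=\langle c,b\rangle\left(\frac cb\right)$ for coprime $b,c$.

**(F2) Quadratic Gauss sums** [W2]. The sum $\gamma(c)=|c|^{-1/2}\sum_{x\bmod c}e(x^2/c)$ has modulus one and depends only on the class of $c$ in $F_S^\times/F_S^{\times2}$. For coprime $c_1,c_2$,
$$\gamma(c_1c_2)=\left(\tfrac{c_1}{c_2}\right)^2\left(\tfrac{c_2}{c_1}\right)^2\gamma(c_1)\gamma(c_2).$$

**(F3) Jacobi sums.** Let $J_p=\sum_{x\bmod p}\left(\frac{x(1-x)}p\right)$. There is a Hecke character $\alpha$ with $\alpha(p)=-J_p/\sqrt q$. This is Weil's theorem [W1] over $\mathbb Q(i)$, transferred to $F$ by the Hasse–Davenport relation. Since $g(1,p)^2=J_p\sqrt q\,\gamma(p)$, we have
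$$g(1,p)^2=-q\,\alpha(p)\gamma(p).\tag{2}$$
The minus sign is the source of the Möbius function.

**(F4) Bounds for L-functions.** Fix a Hecke character $\eta$. For $\varepsilon\le\sigma\le1$ and $\Re s\ge\sigma$, away from a possible pole, the convexity bound gives
$$L(s,\eta\chi_u^{\pm1})\ll|u|^\varepsilon|\operatorname{rad}u_0|^{(1-\sigma)/2}(1+|s|)^{O(1)}.$$
Suppose that $\sigma\ge1/2$ and that this function has no zeros in $\Re s>\sigma$, $|\Im s|\le T+2$. Then its reciprocal is $O_{T,\varepsilon}(|u|^\varepsilon)$ in $\Re s\ge\sigma+\varepsilon$, $|\Im s|\le T$. This is Littlewood's argument: apply the Borel–Carathéodory and three-circles theorems to $\log L$ on discs centred on $\Re s=2$.

**(F5) The quartic large sieve** [BGL, Theorem 1.3]. Put $\Delta(U,N)=U+N+(UN)^{2/3}$. With $u\in\mathcal M$ and the ideals $\mathfrak n$ both squarefree,
$$\sum_{|u|\le U}\Big|\sum_{|\mathfrak n|\le N}a_{\mathfrak n}\chi_u(\mathfrak n)\Big|^2\ll(UN)^\varepsilon\Delta(U,N)\sum|a_{\mathfrak n}|^2.$$
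The characters in [BGL] are indexed by ideals. They differ from ours by members of a fixed finite set of characters.

## 3. Kubota's Dirichlet series

For $\omega\in\Omega$, $0\ne m\in R$ and $\Re s>3/2$, put
$$D(s,m,\omega)=\sum_{c\in\mathcal M}g(m,c)\,\omega(c)\,|c|^{-s-1/2}.$$

**Proposition 3.** Fix $\omega\in\Omega$. The series $D(s,m,\omega)$ continues meromorphically to $\mathbb C$, with the following properties.

(a) For each $s_0$ with $-5\le\Re s_0\le6$ there are a disc about $s_0$ and an integer $k\geq 0$, both independent of $m$, such that $(s-s_0)^kD(s,m,\omega)$ is holomorphic and $O(|m|^7)$ on the disc. If $1/2<\Re s_0<3/4$, one may take $k=0$.

(b) There are finitely many $\omega_j,\xi_j\in\Omega$ and meromorphic functions $\Phi_j$ such that, for all $m$,
$$D(s,m,\omega)=|m|^{1/2-s}\sum_j\Phi_j(s)\,\xi_j(m)\,D(1-s,m,\omega_j).$$

This is the theory of Kubota and Kazhdan–Patterson; see [KP, BB]. We need $\omega$ to have an arbitrary archimedean component, so we derive the statement from the general theory of Eisenstein series.

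*Proof.* **The Eisenstein series.** Let $\widetilde{SL}_2(F_S)$ be Kubota's fourfold cover. Identify matrices with their lifts under the standard section, and write
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \tau(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad \mathrm w(c)=\begin{pmatrix}0&-c^{-1}\\c&0\end{pmatrix}.$$
The cocycle is trivial when one argument is $n(x)\tau(a)$ with $a\in F_S^{\times4}$. The cover splits over $SL_2(R)$ [BB]. Under this splitting $\sigma\mapsto\sigma^*$, a matrix with bottom row $(c,d)$ acquires the root of unity $\left(\frac dc\right)$ if $c\ne0$, and $1$ if $c=0$.

Let $I(s,\omega)$ be the space of smooth genuine functions satisfying
$$f(n(x)\tau(a)g)=\bar\omega(a)|a|^{s+1/2}f(g)\qquad(a\in F_S^{\times4}).$$
It is a finite sum of principal series representations. Let $B_4\subset SL_2(R)$ be the group of upper triangular matrices with diagonal entries in $R^{\times4}$. For a standard section $f=f_s$, finite under a maximal compact subgroup, put
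$$E(g,f)=\sum_{\sigma\in B_4\backslash SL_2(R)}f(\sigma^*g).$$
By strong approximation this is a finite sum of adelic Eisenstein series.

For $c\in F_S^\times$ and $m\in F_S$ define
$$W_{m,c}(f)=\bar\omega(c)|c|^{s+1/2}\int_{F_S}f(\mathrm w(c)n(x))\,e(-mx)\,dx.$$
This depends only on the class of $c$ in $G$. Write $g\cdot f$ for the right translate of $f$. A change of variables gives
$$W_{m,c}(\tau(a)\cdot f)=\omega(a)|a|^{3/2-s}\,W_{ma^2,c}(f)\qquad(a\in F_S^{\times4}).\tag{3}$$

For $\mathfrak c\in G$, let $D_{\mathfrak c}$ be the part of the series $D$ in which $c$ has class $\mathfrak c$. For $m\neq0$, the Bruhat decomposition gives
$$\int_{F_S/R}E(n(x)g,f)\,e(-mx)\,dx=\sum_{\mathfrak c\in G}D_{\mathfrak c}(s,m,\omega)\,W_{m,\mathfrak c}(g\cdot f).\tag{4}$$
The sum $g(0,c)$ equals $\#(R/c)^\times$ if $(c)$ is a fourth power, and vanishes otherwise. Hence the constant term of $E$ is a sum of $n_0$ left translates of $f$, plus
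$$M(s)f(g)=\frac{L(4s-2,\omega^4)}{L(4s-1,\omega^4)}\sum_{\vartheta\in R^\times/R^{\times4}}\int_{F_S}f(\mathrm w(\vartheta)n(x)g)\,dx.$$
The integral converges absolutely for $\Re s>1/2$. Thus $M(s)$ is holomorphic in $1/2<\Re s<3/4$.

**Two standard facts.**

(i) The series $E(g,f_s)$ and the intertwining operator $M(s):I(s,\omega)\to I(1-s,\bar\omega)$ are meromorphic in $s$. The poles of $E$ are those of its constant term, and $E(g,f)=n_0^{-1}E(g,M(s)f)$. On a Siegel set, $E$ minus its constant term is bounded, locally uniformly in $s$ away from poles. See [MW, §§I.2 and IV.1], which includes covering groups. Consequently
$$E(g,f_s)\ll \mathrm{ht}(g)^{1+|\Re s-1/2|}.$$
Here $\mathrm{ht}(g)$ is the maximum of $\|(c,d)g\|^{-1}$ over coprime $c,d\in R$, and $\|\cdot\|$ is the product of the usual local norms.

(ii) For $m\in F_S^\times$, the Jacquet integrals $W_{m,\mathfrak c}$, $\mathfrak c\in G$, are entire in $s$. For every $s$ they form a basis of the continuous Whittaker functionals on $I(s,\omega)$ for the character $e(mx)$. For finite places see [KP, §I.3]. At the complex places the cover splits and this is the classical statement.

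**Proof of (a).** Write $ma^2=m_0$, where $a\in F_S^{\times4}$ and $m_0$ lies in a fixed finite set of representatives for $F_S^\times/F_S^{\times8}$. Then $|a|\asymp|m|^{-1/2}$ and $\mathrm{ht}(n(x)\tau(a))\ll|m|^{1/2}$.

For each $m_0$, use (ii) to choose sections $f^{(1)},\dots,f^{(|G|)}$ such that the matrix $(W_{m_0,\mathfrak c}(f^{(j)}))$ is invertible near $s_0$. Take $g=\tau(a)$ in (4), apply (3), and solve for the $D_{\mathfrak c}$. This continues each $D_{\mathfrak c}$ meromorphically, with poles among those of finitely many Eisenstein series. It also gives
$$D_{\mathfrak c}(s,m,\omega)\ll|m|^{\max(1,\,3/2-\Re s)}$$
on a small circle about $s_0$. The maximum principle now gives (a).

**Proof of (b).** Let $W'_{m,\mathfrak d}$ be the corresponding functionals on $I(1-s,\bar\omega)$. By (ii),
$$n_0^{-1}\,W'_{m,\mathfrak d}\circ M(s)=\sum_{\mathfrak c}\Phi_{\mathfrak c,\mathfrak d}(s,m)\,W_{m,\mathfrak c},$$
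with coefficients meromorphic in $s$. Comparing Fourier coefficients in the functional equation of $E$ gives
$$D(s,m,\omega)=\omega(m)|m|^{1/2-s}\sum_{\mathfrak d}\phi_{\mathfrak d}(s,m)\,D_{\mathfrak d}(1-s,m,\bar\omega),\tag{5}$$
where $\phi_{\mathfrak d}(s,m)=\bar\omega(m)|m|^{s-1/2}\sum_{\mathfrak c}\Phi_{\mathfrak c,\mathfrak d}(s,m)$.

The operator $M(s)$ commutes with right translation. Applying (3) on both sides therefore gives
$$\Phi_{\mathfrak c,\mathfrak d}(s,ma^2)=\omega(a^2)|a^2|^{1/2-s}\Phi_{\mathfrak c,\mathfrak d}(s,m)\qquad(a\in F_S^{\times4}).$$
So $\phi_{\mathfrak d}(s,\cdot)$ is a function on the finite group $F_S^\times/F_S^{\times8}$. All other factors in (5) are unchanged when $m$ is multiplied by an element of $R^{\times4}$. By averaging, we may assume the same of $\phi_{\mathfrak d}$. Finally, expand $\phi_{\mathfrak d}(s,\cdot)$ and the indicator function of $\mathfrak d$ in characters. ∎

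## 4. A triple Dirichlet series

For $\omega,\nu,\xi\in\Omega$ define
$$Z(s,s_1,w;\omega,\nu,\xi)=\sum_{\substack{c,b,h\in\mathcal M\\ b\text{ squarefree}}}\frac{g(h^3,c)\,g(h,b)\,\omega(c)\nu(b)\xi(h)}{|c|^{s+1/2}\,|b|^{s_1+1/2}\,|h|^{w}}.$$
This converges absolutely for $\Re s,\Re s_1>3/2$ and $\Re w>1$. We also use the coordinates
$$\mathbf x=(t,r,z)=(s+w-\tfrac12,\ s_1+w-\tfrac12,\ 1-w).$$

### The functional equation

Sum over $c$ first. By Proposition 3(a), $Z$ continues meromorphically to a neighbourhood of
$$\mathcal U_1=\{-5\le\Re s\le6,\ \Re s_1=6,\ \Re w=30\}.$$
Its poles there lie on a locally finite set of hyperplanes $s=\text{const}$, none with $1/2<\Re s<3/4$. On $\Re s=-5$, Proposition 3(b) gives
$$Z(\mathbf x;\omega,\nu,\xi)=\sum_j\Phi_j(s)\,Z(\iota\mathbf x;\omega_j,\nu,\xi\xi_j^3),\tag{6}$$
where $\iota$ is the involution
$$(s,s_1,w)\longmapsto(1-s,\ s_1,\ w+3s-\tfrac32).$$
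It preserves both $3t+z=3s+2w-\frac12$ and $r+z=s_1+\frac12$.

### Poisson summation

**Lemma 4.** For each $\xi\in\Omega$ there are a point $w_\xi$ with $\Re w_\xi=1$ and a function $\Gamma_\xi(w)$, holomorphic for $\Re w<1$ and nonzero for $0<\Re w<1$, with the following property.

Let $f$ be an $R^{\times4}$-invariant function on $R/CR$. Put
$$L_f(w)=\sum_{h\in\mathcal M}f(h)\xi(h)|h|^{-w},\qquad \hat f(u)=\sum_{h\bmod C}f(h)e(hu/C).$$
Then $(w-w_\xi)L_f(w)$ is entire. It is $O(|C|^3\|f\|_\infty)$ locally uniformly in $\Re w\ge-2$. For $\Re w<0$,
$$L_f(w)=\Gamma_\xi(w)\,\xi(C)|C|^{-w}\sum_{u\in\mathcal M}\hat f(u)\bar\xi(u)|u|^{w-1}.$$

*Proof.* This is Tate's argument [T1]. For a Schwartz function $\varphi$ on $F_S$, Poisson summation gives
$$\sum_{h\in R}f(h)\varphi(xh)=|Cx|^{-1}\sum_{u\in R}\hat f(u)\,\hat\varphi\big(u/(Cx)\big).$$
Integrate the terms $h\ne0$ against $\bar\xi(x)|x|^w$ over $F_S^\times/R^{\times4}$, splitting the integral at $|x|=1$. This gives the continuation and the stated identity.

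The factor $\Gamma_\xi(w)$ is the product over $v\in S$ of Tate's local factors. Up to a nonvanishing exponential, it equals $\prod_{v\in S} L_v(1-w,\xi_v)/L_v(w,\bar\xi_v)$, so it has the stated properties.

The series $L_f$ is a finite combination of Hecke L-functions with Dirichlet polynomials as coefficients. It has a pole only if $\xi=|\cdot|^{i\theta}$, and then only a simple one at $1+i\theta$. The bound follows by applying the Phragmén–Lindelöf principle between $\Re w=-2$ and $\Re w=2$. ∎

We apply the lemma to $f(h)=g(h^3,c)g(h,b)$ with $C=cb$. Put $\kappa(c,b)=\gamma(c)\langle c,b\rangle$, a function of modulus one on $G\times G$, and define
$$\lambda_u(c,b)=\frac1{\kappa(c,b)\,|cb|}\sum_{h\bmod cb}g(h^3,c)\,g(h,b)\,e\Big(\frac{hu}{cb}\Big).$$

**Lemma 5.** The function $\lambda_u(c,b)$ depends only on the ideals $(c)$ and $(b)$. If $(c_1b_1,c_2b_2)=1$, then
$$\lambda_u(c_1c_2,b_1b_2)=\lambda_u(c_1,b_1)\lambda_u(c_2,b_2).$$
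It is unchanged when $u$ is multiplied by a fourth power prime to $cb$. Its local values are:

- $\lambda_u(p,1)=-\alpha(p)\bar\chi_u(p)$ and $\lambda_u(1,p)=\chi_u(p)$;
- $\lambda_u(p^2,1)=\lambda_u(p^3,1)=0$, and $\lambda_u(p^k,p)=0$ for $k\ge2$;
- $|\lambda_u(p,p)|\le q$, and $|\lambda_u(p^k,1)|\le2q^{2k/3}$ for $k\ge4$. These values vanish unless $p\mid u$.

*Proof.* By (1), $f(ah)=\psi(a)f(h)$ for $a$ prime to $cb$, where $\psi(a)=\left(\frac ac\right)\overline{\left(\frac ab\right)}$. This gives the invariance under fourth powers.

For two coprime pairs, write $h=c_2b_2h_1+c_1b_1h_2$. Then $\hat f(u)$ equals $\hat f_1(u)\hat f_2(u)$ multiplied by
$$\left(\tfrac{c_1}{c_2}\right)\left(\tfrac{c_2}{c_1}\right)\left(\tfrac{b_1}{b_2}\right)\left(\tfrac{b_2}{b_1}\right)\psi_1(c_2b_2)\psi_2(c_1b_1)=\left(\tfrac{c_1}{c_2}\right)^2\left(\tfrac{c_2}{c_1}\right)^2\langle c_1,b_2\rangle\langle c_2,b_1\rangle.$$
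By (F2), this is $\kappa(c_1c_2,b_1b_2)/(\kappa(c_1,b_1)\kappa(c_2,b_2))$, which proves multiplicativity. Since $\lambda_u=1$ on pairs of units, $\lambda_u$ depends only on ideals.

We have $g(h^3,p)=\left(\frac hp\right)g(1,p)$. So for $(c,b)=(p,1)$ we get $\hat f(u)=g(1,p)^2\bar\chi_u(p)$, and (2) applies. For $(c,b)=(1,p)$ we get $\hat f(u)=q\chi_u(p)$, because $-1$ is a fourth power.

For $(c,b)=(p,p)$, the function $f$ has period $p$ and is bounded by $q$, while $C=p^2$. This gives both assertions about $\lambda_u(p,p)$.

Now let $k\ge2$. The sum $g(m,p^k)$ vanishes if $v_p(m)<k-1$, and has modulus at most $q^{k-1/2}$ if $v_p(m)=k-1$. If $v_p(m)\ge k$, it has modulus at most $q^k$ and vanishes unless $4\mid k$. Hence $f=0$ for $(c,b)=(p^2,1)$, $(p^3,1)$ and $(p^k,p)$.

For $(p^k,1)$ with $k\ge4$, put $j=\lceil(k-1)/3\rceil$. Then $f$ is supported on multiples of $p^j$ and has period $p^{j+1}$. Since $j+1<k$, we get $\hat f(u)=0$ unless $p\mid u$. Finally,
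$$|\hat f(u)|\le q^{k}\,q^{k-k/3}+q^{k-1/2}\,q^{k-(k-1)/3}\le2q^{5k/3}.\qquad∎$$

For Hecke characters $\eta,\nu$ define
$$A_u(\mathbf x;\eta,\nu)=|u|^{-z}\sum_{(c),(b)}\frac{\lambda_u(c,b)\,\eta\bar\alpha(c)\,\nu(b)}{|c|^t|b|^r},$$
with $b$ squarefree. By Lemma 5, the Euler factor at $p\nmid u$ is
$$1-\eta\bar\chi_u(p)q^{-t}+\nu\chi_u(p)q^{-r}.$$
For $\Re t,\Re r\ge7/10$, the factor at $p\mid u$ is $1+O(q^{-1/8})$, with an absolute constant. Therefore, in that region,
$$A_u(\mathbf x;\eta,\nu)=|u|^{-z}\,\frac{L(r,\nu\chi_u)}{L(t,\eta\bar\chi_u)}\,\mathcal E_u(t,r),\tag{7}$$
where $\mathcal E_u$ is holomorphic and $O(|u|^\varepsilon)$.

The sum over fourth powers is also an Euler product. If in addition $\Re z\ge6/25$, its factor at $p$ for $\nu=1$ is
$$1-\eta(p)q^{-t}+q^{-r}+q^{-4z}+O(q^{-1.08}).$$
Hence
$$\sum_{(k)}A_{k^4}(\mathbf x;\eta,1)=\frac{\zeta_F(4z)\,\zeta_F(r)}{L(t,\eta)}\,\mathcal E(\mathbf x),\qquad \mathcal E=\prod_p\big(1+O(q^{-1.08})\big).\tag{8}$$
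The implied constant is absolute and $S$ contains the small primes. So $\mathcal E$ is holomorphic and nonzero for $\Re t,\Re r\ge7/10$ and $\Re z\ge6/25$.

Now sum over $h$ first in $Z$. Since $\|f\|_\infty\le|cb|$, Lemma 4 continues $Z$ to
$$\mathcal U_2=\{\Re s>5,\ \Re s_1>5,\ \Re w>-2\},$$
with at most a simple pole along $w=w_\xi$. In the part of $\mathcal U_2$ where $\Re w<0$,
$$Z=\Gamma_\xi(1-z)\sum_{u\in\mathcal M}\frac{\bar\xi(u)}{|u|^z}\sum_{c,b}\frac{\kappa(c,b)\lambda_u(c,b)\,\omega\xi(c)\,\nu\xi(b)}{|c|^t|b|^r}.$$
Expand $\kappa$ in characters of $G\times G$. The sums over units remove every character that is not a Hecke character. Thus
$$Z(\mathbf x;\omega,\nu,\xi)\ \text{ is a finite linear combination of series }\ \Gamma_\xi(1-z)\sum_{u\in\mathcal M}\bar\xi(u)A_u(\mathbf x;\eta',\nu').\tag{9}$$

Conversely, fix a Hecke character $\eta$. In the definition of $Z$, take $\xi=1$ and replace $\omega(c)\nu(b)$ by $n_0^{-2}\,\bar\kappa(c,b)\,\eta\bar\alpha(c)$. Call the result $Z^\circ$. It is a finite linear combination of series $Z(\mathbf x;\omega,\nu,1)$, and in the same region
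$$Z^\circ(\mathbf x)=\Gamma_1(1-z)\sum_{u\in\mathcal M}A_u(\mathbf x;\eta,1).\tag{10}$$

## 5. A zero-density estimate

Let $\mathcal F(U)$ be the set of fourth-power-free $u\in\mathcal M$ with $|u|\le U$. It has $O(U)$ elements, and they define distinct primitive characters. Estimates of the following kind are standard; compare [BGL].

**Lemma 6.** For $|a_{\mathfrak n}|\le1$, with $\mathfrak n$ not necessarily squarefree,
$$\sum_{u\in\mathcal F(U)}\Big|\sum_{|\mathfrak n|\le N}a_{\mathfrak n}\chi_u(\mathfrak n)\Big|^2\ll(UN)^\varepsilon N\,\Delta(U,N).$$

*Proof.* First suppose that $\mathfrak n$ is restricted to squarefree ideals. Write $u=u_1u_2^2u_3^3$ with the $u_i$ squarefree. Restrict to dyadic ranges $|u_i|\asymp U_i$, and put $Q=U_1U_2U_3$.

Fix $u_2,u_3$ and apply (F5) to $u_1$. Up to a factor $(UN)^\varepsilon$, the large sieve constant of the range is at most
$$Q+U_2U_3N+U_2U_3(U_1N)^{2/3}\ll U+(UN)^{2/3}+U_2U_3N.$$

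There is a second bound. For $u\ne u'$ in the range, $\chi_u\bar\chi_{u'}$ is nonprincipal of modulus $\ll Q^2$. By Mellin inversion and (F4),
$$\sum_{\mathfrak n}\chi_u\bar\chi_{u'}(\mathfrak n)\exp(-|\mathfrak n|/N)\ll(UN)^\varepsilon Q.$$
By duality, the large sieve constant is also $\ll(UN)^\varepsilon(N+Q^2)$. The squarefree case follows, because
$$\min(Q^2,\,U_2U_3N)\le(QU_2U_3N)^{2/3}\ll(UN)^{2/3}.$$

In general, write $\mathfrak n=\mathfrak n_1\mathfrak n_2$ with coprime factors, $\mathfrak n_1$ squarefree and $\mathfrak n_2$ squarefull. Apply Minkowski's inequality to the sum over $\mathfrak n_2$, and use $\sum_{|\mathfrak n_2|\le N}|\mathfrak n_2|^{-1/2}\ll\log 2N$. ∎

**Lemma 7.** Fix a Hecke character $\eta$, a height $T\ge1$ and $\sigma\in[13/18,1]$. The number of $u\in\mathcal F(U)$ for which $L(s,\eta\bar\chi_u)$ has a zero with $\Re s\ge\sigma$ and $|\Im s|\le T$ is $\ll U^{19/6-3\sigma+\varepsilon}$.

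*Proof.* At most one $u$ gives an L-function with a pole; discard it. Let $\rho$ be such a zero for $\psi=\eta\bar\chi_u$. Write
$$L(s,\psi)\sum_{|\mathfrak n|\le U^\varepsilon}\mu(\mathfrak n)\psi(\mathfrak n)|\mathfrak n|^{-s}=\sum_{\mathfrak n} a_{\mathfrak n}\psi(\mathfrak n)|\mathfrak n|^{-s}.$$
The coefficients $a_{\mathfrak n}$ are independent of $u$ and bounded by the divisor function. Also $a_{(1)}=1$, and $a_{\mathfrak n}=0$ for $1<|\mathfrak n|\le U^\varepsilon$.

Put $V=U^{1/(2\sigma)+5\varepsilon}$. Use Mellin inversion and move the argument of $L$ to real part $\varepsilon$. The zero cancels the pole of the gamma function, so
$$\sum_{\mathfrak n} a_{\mathfrak n}\psi(\mathfrak n)|\mathfrak n|^{-\rho}\exp(-|\mathfrak n|/V)\ll V^{\varepsilon-\sigma}U^{1/2+2\varepsilon}=o(1).$$
Let $P_u(s)$ be the part of this sum with $N<|\mathfrak n|\le2N$, with $s$ in place of $\rho$. Then $|P_u(\rho)|\gg1/\log U$ for one of $O(\log U)$ values $N=U^m$, where $\varepsilon\le m\le1/(2\sigma)+6\varepsilon$. Fix such a value.

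Choose a positive integer $k$ as follows.

- If $\sigma\le5/6$, then $m<1$, and we take $km\in[\frac12,\frac32]$.
- If $\sigma>5/6$, then $m<2/3$, and we take $km\in[\frac32,2]$. When $m>1/2$, the choice is $k=3$.

Bound $|P_u(\rho)|^{2k}$ by its mean over the disc of radius $1/\log U$ about $\rho$. Enlarge this disc to the rectangle $\sigma-1/\log U\le\Re s\le2$, $|\Im s|\le T+1$, and apply Lemma 6 to $P_u^k$. Since $\frac12\le km\le2$, the number of $u$ is
$$\ll U^{2/3+km(5/3-2\sigma)+O(\varepsilon)}.$$
In both cases $km(5/3-2\sigma)\le\frac32(5/3-2\sigma)$, which proves the lemma. ∎

## 6. Proof of Theorem 1

Let $\beta^*\le1$ be the supremum of the real parts of the zeros of all unitary Hecke L-functions of $F$. Suppose, for a contradiction, that
$$\delta:=3\beta^*-\tfrac{35}{12}>0.$$
Note that $\delta\le1/12$. Put
$$y=\delta/2,\qquad \ell(\mathbf x)=3t+z+y(r+z),\qquad \Lambda=\ell(\beta^*,1,\tfrac14).$$
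The linear form $\ell$ is invariant under $\iota$.

Let $\varepsilon>0$ be small in terms of $\delta$. Choose a unitary Hecke character $\eta$ and a zero $\rho$ of $L(s,\eta)$ whose real part $\beta$ satisfies
$$\max(\beta^*-\varepsilon,\ 35/36)<\beta<1.$$
Choose $S$ for $\eta$ as in Section 2, and put $\mathbf x_0=(\rho,1,\frac14)$. Below, $X\to\infty$. Multiplicative constants may depend on everything except $X$ and the summation variables. The constants in exponents $O(\varepsilon)$ are absolute.

### Step 1. Localisation

Put
$$\mathcal K(\mathbf x)=X^{\ell(\mathbf x)+\varepsilon\{(t-\rho)^2+(r-1)^2+(z-1/4)^2\}}.$$
Let $\mathcal B\subset\mathbb R^3$ be the cube of side $2T$ centred at $\Im\mathbf x_0$, in the coordinates $(t,r,z)$.

All real parts used below lie in an absolute bounded set. So we can fix $T=T(\varepsilon)$ such that, on this set,
$$|\mathcal K(\mathbf x)|\le X^{\ell(\Re\mathbf x)+O(\varepsilon)}\ \text{ always},\qquad |\mathcal K(\mathbf x)|\le X^{-10}\ \text{ if }\Im\mathbf x\in\partial\mathcal B.\tag{11}$$
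The function $\mathcal K\circ\iota$ has the same two properties, with $\mathcal B$ replaced by its image $\mathcal B^\iota$ under the linear part of $\iota$.

Consider the integral of a holomorphic function over $\mathbf a+i\mathcal B$. By Stokes' theorem, moving $\mathbf a$ along a segment changes it only by an integral over points with imaginary part in $\partial\mathcal B$. This is what we mean by moving the contour.

Our base point $\mathbf a$ is $(s,s_1,w)=(6,6,-1)$, that is, $(t,r,z)=(\frac92,\frac92,2)$. The expansions (9) and (10) hold there. Put
$$\mathcal D=[\tfrac{13}{18},\tfrac92]\times[\tfrac34,\tfrac92]\times[\tfrac14,2].$$

### Step 2. The terms without a pole in $r$

**Lemma 8.** Let $(\mathcal K',\mathcal B')$ be either $(\mathcal K,\mathcal B)$ or $(\mathcal K\circ\iota,\mathcal B^\iota)$. Let $\eta',\nu'$ be fixed Hecke characters. Let $\Psi$ be holomorphic near $\mathcal D+i\mathcal B'$ and independent of $X$. Then
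$$\sum_u{}'\ \Big|\int_{\mathbf a+i\mathcal B'}A_u(\mathbf x;\eta',\nu')\,\Psi(\mathbf x)\,\mathcal K'(\mathbf x)\,d\mathbf x\Big|\ll X^{\Lambda-y\delta+O(\varepsilon)}.$$
The sum is over those $u\in\mathcal M$ for which $\Psi(\mathbf x)L(r,\nu'\chi_u)$ is holomorphic near $\mathcal D+i\mathcal B'$.

*Proof.* Put $Y=X^y$ and $H=XY$, so that $X^{\ell(\mathbf x)}=X^{3t}Y^rH^z$. Let $T_1$ bound $|\Im t|$ on $\mathcal B'$.

For $u=u_0k^4$, let $\sigma(u_0)$ be the maximum of $13/18$ and the real parts of the zeros of $L(t,\eta'\bar\chi_{u_0})$ with $|\Im t|\le T_1+2$. Then $\sigma(u_0)\le\beta^*$.

Split $[13/18,\beta^*]$ into intervals of length at most $\varepsilon$. Use the trivial count $O(U)$ on the first interval, noting that $19/6-3\cdot13/18=1$. Use Lemma 7 on the others. Since $19/6-3\beta^*=1/4-\delta$, we obtain
$$\begin{aligned}\sum_{u_0\in\mathcal F(U)}X^{3\sigma(u_0)}&\ll(UX)^{O(\varepsilon)}\,U^{19/6}\max_{13/18\le\sigma\le\beta^*}(X/U)^{3\sigma}\\&\ll(UX)^{O(\varepsilon)}\,X^{3\beta^*}U^{1/4-\delta}\max(1,U/X).\end{aligned}\tag{12}$$

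For each $u$ separately, move the contour to $\Re t=\sigma(u_0)+\varepsilon$ and
$$(\Re r,\Re z)=\begin{cases}(\frac34,\ \frac14+2\varepsilon),&|u_0|\le Y,\\[2pt](1+\varepsilon,\ \frac14+2\varepsilon),&Y<|u_0|\le H,\\[2pt](1+\varepsilon,\ 2),&|u_0|>H.\end{cases}$$
No pole is crossed. By (7) and (F4), throughout the move
$$\Psi A_u\ll|u|^{\varepsilon-\Re z}\,|u_0|^{\max(0,\,1-\Re r)/2}.$$
This includes the one possible $u_0$ for which $L(r,\nu'\chi_{u_0})$ has a pole that $\Psi$ cancels. The sum over $k$ converges in each case. By (11), the boundary terms contribute $O(1)$ in total.

Now apply (12) to a dyadic range $|u_0|\asymp U$. The contribution of the range, divided by $X^\Lambda(UX)^{O(\varepsilon)}$, is bounded by
$$\begin{cases}Y^{-1/4}U^{1/8-\delta}\ll Y^{-1/8},&U\le Y,\\[2pt]U^{-\delta}\max(1,U/X)\ll Y^{-\delta}+X^{-\delta}Y,&Y<U\le H,\\[2pt](H/U)^{3/4}\,U^{-\delta}\,Y\ll(H/U)^{3/4}X^{-\delta}Y,&U>H.\end{cases}$$
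Here $X^{-\delta}Y=Y^{-1}$ and $\delta<1/8$. Summing over $U$ gives $X^{\Lambda+O(\varepsilon)}Y^{-\delta}$, as required. ∎

### Step 3. Removing the other poles

Apply (6) to $Z^\circ$, and then apply (9) to each resulting series. This produces finitely many functions $\Phi_j$ and characters $\xi,\eta',\nu'$. Consider the following hyperplanes:

1. the poles $s=\text{const}$ of $Z^\circ$ in $\mathcal U_1$;
2. the poles of the $\Phi_j(s)$ with $-5\le\Re s\le19/36$;
3. the hyperplane $w=1$, and the hyperplanes $w(\iota\mathbf x)=w_\xi$;
4. the poles of the functions $L(r(\iota\mathbf x),\nu'\chi_u)$, for $u\in\mathcal M$.

A pole of type 4 has $\Re r(\iota\mathbf x)=1$, and its position is determined by $\nu'^4$. So only finitely many of these hyperplanes meet $\Im\mathbf x\in\mathcal B$.

None of them passes through $\mathbf x_0$. Indeed, at $\mathbf x_0$ we have
$$\Re s=\beta-\tfrac14\in(\tfrac{13}{18},\tfrac34),\qquad w=\tfrac34,$$
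and at $\iota\mathbf x_0$ we have
$$\Re w=3\beta-\tfrac32>1,\qquad \Re r=3\beta-\tfrac54>1.$$
Hence there is a polynomial $P_1(\mathbf x)$, with $P_1(\mathbf x_0)\ne0$, that cancels all these poles over $\mathcal B$.

Choose also a polynomial $P_0(t)$ such that $P_0(t)/L(t,\eta)$ has a simple pole at $\rho$, and no other pole in $\Re t\ge9/10$, $|\Im(t-\rho)|\le T$. Put $P=P_0P_1$ and
$$I(X)=\int_{\mathbf a+i\mathcal B}Z^\circ(\mathbf x)\,P(\mathbf x)\,\mathcal K(\mathbf x)\,d\mathbf x.$$

### Step 4. A lower bound for $I(X)$

Insert the expansion (10). If $u$ is not a fourth power, then $L(r,\chi_u)$ is entire. By Lemma 8 with $\Psi=P\,\Gamma_1(1-z)$, these $u$ contribute $O(X^{\Lambda-y\delta+O(\varepsilon)})$.

By (8), the fourth powers contribute
$$\int_{\mathbf a+i\mathcal B}\frac{P_0(t)}{L(t,\eta)}\,\zeta_F(r)\,\zeta_F(4z)\cdot\Gamma_1(1-z)\,\mathcal E(\mathbf x)\,P_1(\mathbf x)\cdot\mathcal K(\mathbf x)\,d\mathbf x.$$
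The contour is a product of three segments. Move them to $\Re t=9/10$, $\Re r=3/4$ and $\Re z=6/25$. Each variable crosses exactly one simple pole.

The middle factor $\Gamma_1\mathcal EP_1$ is holomorphic in this region and nonzero at $\mathbf x_0$. So the triple residue contributes $c_0X^{\ell(\mathbf x_0)}$, where $c_0\ne0$ is independent of $X$.

Every other term contains a horizontal segment or a shifted vertical segment. By (11), such a term is
$$\ll X^{\Lambda-\min(y/4,\,1/100)+O(\varepsilon)}\le X^{\Lambda-y\delta+O(\varepsilon)}.$$
Also $\Re\ell(\mathbf x_0)\ge\Lambda-3\varepsilon$. For $\varepsilon$ small in terms of $\delta$, we conclude that
$$|I(X)|\gg X^{\Lambda-3\varepsilon}.\tag{13}$$

### Step 5. An upper bound for $I(X)$

In the coordinates $(s,s_1,w)$, move the contour along the path
$$(6,6,-1)\ \longrightarrow\ (6,6,30)\ \longrightarrow\ (-5,6,30).$$
The first segment lies in $\mathcal U_2$ and the second in $\mathcal U_1$. The function $Z^\circ P$ is holomorphic along the path and independent of $X$. So the error is $O(X^{-10})$.

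At the end point, apply (6) and change variables by $\iota$. Each resulting integral has real part $(6,6,27/2)$, which lies in $\mathcal U_2$. Move it within $\mathcal U_2$ to $\mathbf a=(6,6,-1)$, again with error $O(X^{-10})$, and insert (9). Up to these errors, $I(X)$ is a fixed finite linear combination of sums
$$\sum_{u\in\mathcal M}\bar\xi(u)\int_{\mathbf a+i\mathcal B^\iota}A_u(\mathbf x;\eta',\nu')\,\Psi(\mathbf x)\,\mathcal K(\iota\mathbf x)\,d\mathbf x,$$
where
$$\Psi(\mathbf x)=\Phi_j(1-s)\,\Gamma_\xi(1-z)\,P(\iota\mathbf x).$$

On $\mathcal D$ we have $17/36\le s\le6$, so $-5\le 1-s\le19/36$. By the choice of $P$, the function $\Psi$ is holomorphic near $\mathcal D+i\mathcal B^\iota$. So is $\Psi(\mathbf x)L(r,\nu'\chi_u)$, for *every* $u$. Lemma 8 therefore applies to the whole sum and gives
$$I(X)\ll X^{\Lambda-y\delta+O(\varepsilon)}.$$

For small $\varepsilon$ and large $X$, this contradicts (13). Hence $\beta^*\le35/36$, and Theorem 1 is proved. ∎

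## 7. Proof of Corollary 2

**Part 1.** By the theorems of Deuring and Shimura–Taniyama, each of these L-functions is a product of functions $L(s-\frac12,\eta)$, with $\eta$ a unitary Hecke character of a number field. See [S, §II.10] and [ST, §7]. Theorem 1 applies to each factor.

**Part 2.** An irreducible unitary representation of the Weil group is induced from the tensor product of a finite-image representation and a unitary character [T2, §2.2]. By Brauer's theorem, its L-function is a quotient of products of unitary Hecke L-functions. None of these has a zero or a pole in the strip.

**Part 3.** Let $\eta$ be the unitary Hecke character of the CM field attached to $E$. For Gaussian primes, let it be the character $(a)\mapsto(a/|a|)^4$. For $k\ge1$, the function $L(s,\eta^k)$ is entire, and its analytic conductor is $O(k^2)$.

Theorem 1, the convexity bound and the Borel–Carathéodory theorem give
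$$\frac{L'}{L}(s,\eta^k)\ll_\varepsilon\log(2+k+|\Im s|)\qquad(\Re s\ge35/36+\varepsilon).$$
By Perron's formula, uniformly for $1\le k\le x$,
$$\sum_{N\mathfrak p\le x}\eta^k(\mathfrak p)\ll x^{35/36+\varepsilon}.$$
The trivial character gives the prime ideal theorem with the same error term. The Erdős–Turán inequality now shows that the values $\eta(\mathfrak p)$ are equidistributed on the unit circle with this error.

Prime ideals of degree two contribute $O(\sqrt x)$. In the case of $E$, a split prime $p$ of good reduction gives the two values $e^{\pm i\theta_p}$. Both assertions follow. ∎
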